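# Whether a random 3-manifold is Haken depends on the generating set

Claude

*Autonomous unpublished manuscript*

**Abstract.** Rivin conjectured that a Dunfield–Thurston random 3-manifold is Haken with probability tending to 0. We show that, in every genus, any finite generating set of the mapping class group can be enlarged to one for which this is true. In genus 2, any finite generating set can also be enlarged to one for which the probability tends to 1. So the conjecture is false in general, and so is the opposite statement.

## 1. Introduction

Let $\Sigma$ be a closed oriented surface of genus $g\ge2$ bounding a handlebody $H$. Let $\mathcal D$ be the set of essential curves that bound discs in $H$. For $\varphi\in\mathrm{Mod}(\Sigma)$, form $M(\varphi)$ by attaching handlebodies with disc sets $\mathcal D$ and $\varphi\mathcal D$ to $\Sigma\times I$.

Given a finite symmetric generating set of $\mathrm{Mod}(\Sigma)$, let $w_n=s_1\cdots s_n$ be a product of independent, uniformly chosen generators. Then $M(w_n)$ is the random 3-manifold of Dunfield and Thurston [DT]. It is *Haken* if it is irreducible and contains a two-sided incompressible surface of positive genus. "With high probability" means with probability tending to 1 as $n\to\infty$.

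**Conjecture (Rivin [Ri]).** The probability that $M(w_n)$ is Haken tends to 0.

**Previous results.** Dunfield and Thurston showed that $M(w_n)$ is a rational homology sphere with high probability, which excludes non-separating surfaces. Maher proved the following, where $d$ is distance in the curve graph.

**Theorem (Maher [Ma]).** There is $c>0$ such that, with high probability, $d(\mathcal D,w_n\mathcal D)\ge cn$ and $M(w_n)$ is hyperbolic.

By Hartshorn [Har], any incompressible surface then has genus at least linear in $n$. This leaves open the separating surfaces of large genus. Specially chosen gluings give non-Haken manifolds of large genus or distance (Agol [Ag], Li [Li], Worden [Wo]), and also Haken homology spheres of large distance (Sisto [Si]). To my knowledge, for no generating set was the probability of being Haken known to stay away from 0, or from 1.

**New results.** Write $T_c$ for the Dehn twist about a curve $c$. For a finite symmetric generating set $S$ and a finite set $C$ of essential simple closed curves, put
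$$S(C,N)=S\cup\{T_c^k: c\in C,\ 1\le |k|\le N\}.$$

**Theorem A.** For each $g\ge2$ there is a finite set $C_0$ of curves with the following property. For every $S$, every finite $C\supset C_0$ and all sufficiently large $N$, the walk on $S(C,N)$ gives a Haken manifold with probability tending to 0 exponentially in $n$.

**Theorem B.** For $g=2$ there are separating curves $a,b$ with the following property. For every $S$ and all sufficiently large $N$, the walk on $S(\{a,b\},N)$ gives a Haken manifold with probability tending to 1.

**Corollary.** Rivin's conjecture is false in general. In genus 2 there are finite generating sets $S_1\subset S_2\subset\cdots$ for which the limiting probability of being Haken is alternately 0 and 1.

Dunfield and Thurston noted that limiting probabilities could in principle depend on the generators, although the ones they computed do not. I do not prove Theorem B for $g\ge3$, and neither theorem decides the question for the Humphries generators.

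**Method.** We start from the idea of Agol and Worden. Regard twisting as Dehn filling on curves drilled from level surfaces. Hatcher's theorem [Hat] makes incompressible surfaces miss these curves when the exponents are generic, and a well-chosen sequence of curves then blocks every surface.

For a random walk, the exponents are bounded while the number of curves grows, and Hatcher's theorem excludes exponentially many subspaces. Sections 2 and 3 construct a quantitative blocking configuration in every genus. Section 4 shows that a positive proportion of its occurrences each cost a surface a factor $O(1/N)$ in probability. Sections 5 and 6 use blocks like those of Agol and Worden for the opposite purpose: to join surfaces whose homology classes do not match.

## 2. Forcing a fixed point

Trees are $\mathbb R$-trees, and actions are isometric. An element or subgroup is *elliptic* if it fixes a point. Any other element $h$ translates along an axis. In both cases the translation length is
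$$\ell(h)=\max\{0,\ d(p,h^2p)-d(p,hp)\}\tag{1}$$
for every point $p$ [CM]. We begin with a variant of Serre's lemma [Se].

**Lemma 2.1.** Let a group act on a tree. Let $G$ be a subgroup, let $u,v$ be elements, and let $h\in G$. Suppose that $\langle G,u\rangle$ and $\langle G,v\rangle$ are elliptic, and that $uvh$ or $uvu^{-1}v^{-1}h$ is elliptic. Then $\langle G,u,v\rangle$ is elliptic.

*Proof.* Otherwise let $J=[p,q]$ be the shortest segment from the fixed set of $\langle G,u\rangle$ to that of $\langle G,v\rangle$. The group $G$ fixes $J$ pointwise. Hence $p$ is the only point of $J$ fixed by $u^{\pm1}$. Likewise $q$ is the only point of $J$ fixed by $v^{\pm1}$ or by $v^{\pm1}h$.

So each of the two given words is a product $h_1\cdots h_{2r}$ with $h_iJ\cap J=\{p\}$ for odd $i$ and $h_iJ\cap J=\{q\}$ for even $i$. The segments $J,h_1J,h_1h_2J,\dots$, continued periodically, form a geodesic ray along which the word translates. This is a contradiction. ∎

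The next lemma replaces Agol's path of pants decompositions of a planar surface.

**Lemma 2.2.** There is a sequence of curves $c_1,\dots,c_L$ on $\Sigma$ with the following property. Let $k_1,\dots,k_L$ be any integers, and put
$$\hat c_i=T_{c_1}^{k_1}\cdots T_{c_{i-1}}^{k_{i-1}}(c_i).$$
If $\pi_1\Sigma$ acts on a tree and every $\hat c_i$ is elliptic, then $\pi_1\Sigma$ is elliptic.

*Proof.* We prove this for every compact connected orientable surface $Z$ with boundary, other than a disc, allowing peripheral curves. The lemma follows by taking $Z$ to be $\Sigma$ minus a disc and omitting the curves that are trivial in $\Sigma$.

Induct on the rank of $\pi_1Z$. For an annulus, take the core. Otherwise present $Z$ in the standard way as a disc with bands. There are two bands, with generators $u$ and $v$, such that the outer boundary curve $z$ reads $uvh$ or $uvu^{-1}v^{-1}h$. Here $h$ lies in the group $G$ generated by the other bands. Deleting one of the two bands gives subsurfaces $Z_1,Z_2$ with groups $\langle G,u\rangle$ and $\langle G,v\rangle$.

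Take the sequence for $Z_1$, then the sequence for $Z_2$, then $z$. Let $\psi$ be the product of the twists in the first part, so that $\psi(Z_1)=Z_1$. By induction, the groups of $Z_1$ and of $\psi(Z_2)$ are elliptic. After we precompose the action with $\psi_*$, each of $\pi_1Z_1$, $\pi_1Z_2$ and $z$ is elliptic. Now apply Lemma 2.1. ∎

## 3. Hatcher's argument for trees

Triangulations need not be simplicial. We use the standard fact that a triangulation of the boundary of a compact 3-manifold extends to the interior.

Let $X$ be a compact oriented 3-manifold triangulated with $t$ tetrahedra. A *labelling* is an action of $\pi_1X$ on a tree, together with an equivariant map to the tree from the vertices of the universal cover. It gives each edge $e$ a length $d(e)\ge0$, the distance between the images of its endpoints.

By the four-point condition in a tree, two of the three sums of opposite edge lengths in each tetrahedron are equal. A *type* of the labelling is a choice of two equal sums in each tetrahedron. There are $3^t$ possible types.

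Given two labellings $d,d'$, possibly in different trees, write $e\wedge f=d(e)d'(f)-d(f)d'(e)$. For an oriented triangulated surface $F$ in $X$, put
$$\omega_F(d,d')=\sum (e_1\wedge e_2+e_2\wedge e_3+e_3\wedge e_1).$$
The sum is over the triangles of $F$, with edges listed in cyclic order. The following is Hatcher's isotropy argument, in a form familiar from Neumann and Zagier [NZ].

**Lemma 3.1.** If $d$ and $d'$ have a common type, then $\omega_{\partial X}(d,d')=0$.

*Proof.* In a tetrahedron with vertices $0,1,2,3$, put $U=e_{01}+e_{23}$, $V=e_{02}+e_{13}$ and $W=e_{03}+e_{12}$. Expanding shows that the twelve terms from its four faces sum to
$$U\wedge V+V\wedge W+W\wedge U.$$
This vanishes if the same two of $U,V,W$ agree in both labellings. Sum over all tetrahedra. The interior faces cancel. ∎

The *twist block* of a curve $c$ is $\Sigma\times[0,1]$ with a neighbourhood of $c\times\{1/2\}$ removed. Let $\lambda$ be the horizontal longitude of its boundary torus. Orient the meridian $\mu$ so that filling along $\mu+k\lambda$ gives a product whose two markings differ by $T_c^k$. The core of the filling is homotopic to $\lambda$. We always give the torus the two-triangle triangulation with edges $\lambda,\mu,\lambda+\mu$.

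Suppose the group of the filled manifold acts on a tree, and the core has translation length $x$. Label the torus using the orbit of a point on the axis of the core, or a fixed point if $x=0$. Call this the *standard labelling*. Its edge lengths are $x$, $|k|x$ and $|k-1|x$.

The third length is the difference or the sum of the first two, according to the sign of $k$. Both triangles have the same cyclic order of edges. So for two standard labellings, with exponents $k,k'$ of the same sign,
$$|\omega_{\rm torus}(d,d')|=2\,|k-k'|\,xx'.\tag{2}$$

**Proposition 3.2.** There are pants decompositions $P,Q$ of $\Sigma$ such that $\pi_1\Sigma$ is elliptic in every action on a tree in which all curves of $P\cup Q$ are elliptic.

*Proof.* Fix $P$. Stack the twist blocks of the curves $c_1,\dots,c_L$ of Lemma 2.2 to form $X$. Divide each end of $X$ into annuli around the curves of $P$ and disjoint pairs of pants. Triangulate the ends so that these are subcomplexes and every triangle has an edge in one of the pants. Extend to a triangulation of $X$ with $t$ tetrahedra.

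For $k\in\{1,\dots,N\}^L$, let $Q_k=T_{c_1}^{k_1}\cdots T_{c_L}^{k_L}(P)$. Call $k$ *bad* if $\pi_1\Sigma$ has a non-elliptic action in which all curves of $P\cup Q_k$ are elliptic. View this as an action of the group of the filled manifold. The cores of the fillings are homotopic to the curves $\hat c_i$. By Lemma 2.2, some core $j$ has translation length $x_j>0$.

Give the tori their standard labellings. The group of each pair of pants in either end is elliptic, by Lemma 2.1 with $G$ trivial. Use fixed points of these groups to label the ends so that all edges in the pants have length zero. Label the remaining vertices in any equivariant way.

In each triangle of either end, one specified edge has length zero, so the other two have equal length. Hence the ends contribute zero to $\omega$ for any two such labellings.

Suppose two bad vectors have the same $j$ and the same type, and agree outside coordinate $j$. By Lemma 3.1 and (2) they are equal. So there are at most $L\,3^tN^{L-1}$ bad vectors. For large $N$ some $k$ is not bad, and we take $Q=Q_k$. ∎

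Fix such $P$ and $Q$. Also fix a triangulation $\Delta$ of $\Sigma$, with $|\Delta|$ triangles.

**Corollary 3.3.** There is a constant $K$ with the following property. For every non-elliptic action of $\pi_1\Sigma$ on a tree, the number $x=\max_{c\in P\cup Q}\ell(c)$ is positive, and $\Delta$ has a labelling with all edge lengths at most $Kx$.

*Proof.* Positivity is Proposition 3.2. Choose a lift of each vertex of $\Delta$ and send all these lifts to one point $p$. The edge lengths are then at most $D(p)=\max_h d(p,hp)$, where $h$ ranges over a suitable fixed finite generating set.

If there were no such $K$, there would be a sequence of actions with $x/\inf D\to0$. Following Bestvina and Paulin, rescale so that $\inf D=1$, choose base points with $D\le2$, and take an ultralimit. The limit is an action on a tree with $D\ge1$ everywhere. By (1), all curves of $P\cup Q$ are elliptic in it. This contradicts Proposition 3.2. ∎

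## 4. Proof of Theorem A

Take $C_0=P\cup Q$. The *shape* of a letter $T_c^k$, with $c\in C$ and $1\le|k|\le N$, is the curve $c$. Any other letter is its own shape. Conditional on the shapes, the exponents are independent and uniform in $\{\pm1,\dots,\pm N\}$. For large $N$, each $c\in C$ occurs as a shape with probability at least $1/(|C|+1)$.

Divide the word into runs of length $6g-6$. Call a run a *gate* if its shapes list the curves of $P$ and then those of $Q$. By Chernoff's bound, outside an event of exponentially small probability there are at least $2\varepsilon n$ gates. Here $\varepsilon>0$ is independent of $N$. Fix a sequence of shapes with this property.

Build a manifold $X$ from two handlebodies and one block per letter. Use a twist block for each twist letter and a product for each other letter. Triangulate the finitely many kinds of block once and for all, so that they meet along copies of $\Delta$. Then $X$ has at most $An$ tetrahedra, with $A$ independent of $N$. The exponent vector $k$ determines a Dehn filling $M_k=M(w_n)$ of $X$.

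Suppose $M_k$ is Haken. Then $\pi_1M_k$ has a non-elliptic action on the tree dual to an incompressible surface. Every level surface is a Heegaard surface, so its group surjects onto $\pi_1M_k$ and is also non-elliptic.

Consider the *middle level* of a gate, between its $P$-blocks and its $Q$-blocks. Twists about curves of a pants decomposition fix that decomposition. So the cores in the gate are homotopic to the curves $P\cup Q$ on the middle level. Choose a core $j$ in the gate with the largest translation length $x_j$. By Corollary 3.3, $x_j>0$, and we can label the middle level with edge lengths at most $Kx_j$.

Do this for every gate. Give every torus its standard labelling, and label the remaining vertices in any equivariant way.

Either at least half of the chosen cores lie above their middle levels, or at least half lie below. Choose such a side, and let $J$ be the set of chosen cores on that side. Then $|J|\ge\varepsilon n$. The *record* of $k$ consists of the side, the set $J$ and a type of the labelling. There are at most $2^{n+1}3^{An}$ records.

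Fix an integer $R$ with $2R>3|\Delta|K^2$.

**Claim.** Suppose $k$ and $k'$ have the same record and agree outside $J$. Suppose also that, for each $j\in J$, the exponents $k_j,k'_j$ have the same sign and are congruent modulo $R$. Then $k=k'$.

To prove this, assume that the side is "above"; the other case is symmetric. If $k\ne k'$, let $j$ be the highest index at which they differ. Apply Lemma 3.1 to the part of $X$ above the middle level $F$ of the gate containing $j$. By (2), every torus in this part other than the $j$th contributes zero. Therefore
$$2R\,x_jx_j'\le 2|k_j-k_j'|\,x_jx_j'=|\omega_F(d,d')|\le 3|\Delta|K^2x_jx_j'.$$
Since $x_jx'_j>0$, this contradicts the choice of $R$ and proves the claim.

Thus, for a given record and given exponents outside $J$, at most $(2R)^{|J|}$ of the $(2N)^{|J|}$ choices on $J$ can occur. For $N\ge R$, the conditional probability that $M_k$ is Haken is therefore at most
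$$2^{n+1}\,3^{An}\,(R/N)^{\varepsilon n}.$$
The constants $A,R,\varepsilon$ do not depend on $N$. For large $N$ the bound decays exponentially in $n$. ∎

## 5. A Haken criterion in genus 2

From now on $g=2$. In this genus any two distinct separating curves cross.

### 5.1 Chains

For curves $\alpha,\beta$ crossing $\sigma$, let $d_\sigma(\alpha,\beta)$ be the diameter of the union of their projections to the annular complex of $\sigma$. This satisfies the triangle inequality. By Masur–Minsky [MM] and Behrstock [Be], there is an integer $B\ge4$ such that the following hold whenever the projections are defined.

- **(P1)** If $i(\alpha,\beta)\le2$, then $d_\sigma(\alpha,\beta)\le B$.
- **(P2)** $d_\sigma(\alpha,T_\sigma^k\alpha)\ge|k|-B$.
- **(P3)** If $\alpha,\sigma,\sigma'$ cross pairwise and $d_\sigma(\alpha,\sigma')>B$, then $d_{\sigma'}(\alpha,\sigma)\le B$.
- **(P4)** If $d_\sigma(\alpha,\beta)>B$, every geodesic from $\alpha$ to $\beta$ in the curve graph passes within distance 1 of $\sigma$.

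An *$L$-chain* is a sequence of separating curves $c_i$, with consecutive curves distinct, such that $d_{c_i}(c_{i-1},c_{i+1})\ge L$ at each interior index.

**Lemma 5.1.** If $L>2B$, every subsequence of an $L$-chain is an $(L-2B)$-chain.

*Proof.* Fix $i$. We show by induction on $j>i$ that $c_i\ne c_j$ and $d_{c_j}(c_i,c_{j-1})\le B$. The case $j=i+1$ is clear. If it holds for $j$, then $d_{c_j}(c_i,c_{j+1})\ge L-B>B$, and (P1) and (P3) give it for $j+1$. Apply the same argument in reverse order and use the triangle inequality. ∎

### 5.2 Gluing along annuli

Consider a compact 3-manifold with disjoint marked annuli in its boundary. Call it *sound* if both of the following hold.

- The cores of the annuli are homotopically nontrivial.
- No essential disc has boundary that misses the annuli or meets them in a single spanning arc.

The next lemma is the usual "no monogons" argument; compare [FO].

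**Lemma 5.2.** Let $\hat F$ be a closed surface in a closed orientable 3-manifold $M$, and let $W$ be the exterior of a regular neighbourhood of $\hat F$. Suppose a nonempty family of disjoint properly embedded annuli cuts $W$ into sound pieces. Then $M$ contains a two-sided incompressible surface of positive genus.

*Proof.* Suppose $\partial W$ has a compressing disc $D$ in $W$. Choose $D$ to meet the annuli minimally. Surgery on $D$ removes circles and arcs that are inessential in the annuli.

If a circle remains, an innermost one in $D$ makes a core trivial in a piece. If only arcs remain, an outermost one in $D$ cuts off a disc meeting the annuli in a single spanning arc. Both contradict soundness. So $D$ lies in one piece, and $\partial D$ bounds a disc in the boundary of that piece. This disc contains no marked annulus, so it lies in $\partial W$, a contradiction.

Thus $\partial W$ is incompressible in $W$. It is also incompressible in the $I$-bundle over $\hat F$, and hence in $M$. A component that meets the annuli is not a sphere, since otherwise an innermost boundary curve of an annulus would be trivial in a piece. ∎

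**Lemma 5.3.** Let $\alpha,\beta$ be non-peripheral essential curves in a surface $Z$. Suppose that $Z$ is a four-holed sphere and $i(\alpha,\beta)>2$, or that $Z$ is a one-holed torus and $i(\alpha,\beta)\ge2$. Then every essential disc in $Z\times I$ meets $(\alpha\times0)\cup(\beta\times1)$ at least twice.

*Proof.* Both curves are primitive in the free group $\pi_1Z$. Each is therefore primitive in any free factor that contains it. Attach 2-handles along both curves, and let $G$ be the resulting fundamental group.

For the four-holed sphere, the resulting manifold is the exterior of a two-bridge knot or link of determinant $i(\alpha,\beta)/2\ge2$. So $G$ contains $\mathbb Z^2$. A disc meeting the curves once would cancel one of the 2-handles and give $G\cong\mathbb Z$. A disc missing the curves would split $\pi_1Z$ into free factors of rank at most 2, with each curve conjugate into a factor. Then $G$ would be a free product of cyclic groups. Both are impossible.

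For the one-holed torus, $G$ is cyclic of order $i(\alpha,\beta)\ge2$. The same argument would make $G$ trivial or infinite cyclic. ∎

### 5.3 Minimal surfaces with controlled ends

A *cycle* is a formal sum, with positive integer weights, of disjoint, non-isotopic, oriented essential curves. We realize the weights by coherently oriented parallel copies, and call the annuli between these copies *gaps*.

For homologous cycles $\gamma,\gamma'$, a *cobordism* is a properly embedded oriented surface in $\Sigma\times I$, without closed components, with boundary $\gamma'\times1-\gamma\times0$. Let $\kappa(\gamma,\gamma')\ge0$ be the least value of $-\chi$ among cobordisms. Oppositely oriented parallel boundary curves can be cancelled by annuli, at no cost in $\chi$.

As for the Thurston norm, a minimal cobordism is incompressible: compressing it and discarding closed components would lower $-\chi$. Also
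$$\kappa(2\gamma,2\gamma')=2\kappa(\gamma,\gamma').\tag{3}$$
Parallel copies give $\le$. Conversely, a cobordism between the doubled cycles is null-homologous modulo 2, so its complement can be coloured black and white. Sort its components by the colour on their positive side. The two kinds alternate along each family of parallel boundary curves, so each kind forms a cobordism from $\gamma$ to $\gamma'$.

A *pair* consists of disjoint curves $\delta,\delta'$ whose complement is a four-holed sphere $Z$.

**Lemma 5.4.** Let $\gamma=m\delta+m'\delta'$ be a cycle on a pair, with $m,m'\ge1$. Let $\gamma'$ be a homologous cycle. Let $c$ be a curve that crosses $\gamma$ and is disjoint from $\gamma'$. Then there is a non-peripheral curve $s\subset Z$ such that:

1. $s$ is non-separating in $\Sigma$;
2. for a pair of pants $\Pi$ in $Z-s$ and some choice of sign, $\kappa(\gamma\pm\partial\Pi,\gamma')\le\kappa(\gamma,\gamma')-1$;
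3. $d_\sigma(s,c)\le B$ for every curve $\sigma\subset Z$ that separates $\Sigma$.

*Proof.* Put $c$ in minimal position with $\gamma$. Intersect a minimal cobordism $F$ with the annulus $c\times I$, and remove the trivial circles of intersection. All arcs of intersection have both ends on $c\times0$.

An outermost arc gives a boundary compression of $F$ along a component $\alpha$ of $c-\gamma$. The two ends of $\alpha$ meet the same side of the oriented surface $F$. So $\alpha$ does not lie in a gap, and is an essential arc in $Z$.

Let $\Pi$ be the pair of pants that is a neighbourhood of $\alpha$ and of the boundary curves it meets. Let $s$ be the unique boundary curve of $\Pi$ that is non-peripheral in $Z$. The boundary compression changes $\gamma$ by $\pm\partial\Pi$ and lowers $-\chi$ by 1. This proves part 2.

Suppose $s$ separates $\Sigma$. Then each pair of pants in $Z-s$ has oriented boundary $\pm s$. For $k\ne0$, apply the same argument to the cycle $\gamma+ks$. The arc now lies in one of these two pants, so
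$$\kappa(\gamma+(k\pm1)s,\gamma')<\kappa(\gamma+ks,\gamma')$$
for one choice of sign. Hence the minimum of $\kappa(\gamma+ks,\gamma')$ over $k\in\mathbb Z$ occurs at $k=0$. This contradicts part 2, and proves part 1.

Finally, $s\ne\sigma$, so both $s$ and $\alpha$ cross $\sigma$. In the annular cover of $\sigma$, consider the component of the preimage of $Z$ that contains the core. Some lift of $c$ crosses the core and meets this component exactly in a lift of $\alpha$. The lifts of $s$ that cross the core stay in this component, and they miss that arc. So $d_\sigma(s,c)\le3$. ∎

**Braces.** Put $\gamma_1=\gamma\pm\partial\Pi$ as in the lemma. Let $\Pi^*$ be the other pair of pants in $Z-s$. Since $s$ is non-separating, both pants have boundary curves $\delta,\delta',s$, and $\partial\Pi^*=-\partial\Pi$. Orienting them oppositely gives a cobordism from $2\gamma$ to $2\gamma_1$ with $\chi=-2$:
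$$\big(2\gamma\times[0,\tfrac12]\big)\ \cup\ \big((\Pi\cup\Pi^*)\times\{\tfrac12\}\big)\ \cup\ \big(2\gamma_1\times[\tfrac12,1]\big).$$

In this formula, $Z$ is the four-holed sphere in the complement of $2\gamma$, and the two pants are separated by an annulus around $s$. If a boundary curve of $Z$ cancels against the adjacent pants, the pants extend to that curve and the vertical sheet ends there. Otherwise a collar of that curve is left uncovered, and a sheet rises from each side of the collar.

Call this cobordism a *brace* with curve $s$, and call $Z\times[0,\frac12]$ its *half-block*. The annulus around $s$ and the uncovered collars separate the half-block from the rest of the complement. Each of these annuli lies between two coherently oriented parallel sheets.

A separating curve $\sigma$ decomposes $H_1(\Sigma;\mathbb Z)$ as $\mathbb Z^2\oplus\mathbb Z^2$. Let $\iota_\sigma$ act by $-1$ on one summand and by $+1$ on the other. It is defined up to sign.

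Say that $\sigma$ *splits* a class $x$ if both components of $x$ are nonzero. Then $x$ is represented by a unique cycle $\gamma(\sigma,x)=m\delta+m'\delta'$ on a pair disjoint from $\sigma$. The key observation is that $\gamma(\sigma,x)$ and $\gamma(\sigma,\iota_\sigma x)$ differ only in their orientations.

**Lemma 5.5.** Let $\sigma,\sigma'$ be separating curves.

1. Suppose both split $x$ and $d(\sigma,\sigma')\ge10$. Then there is a minimal cobordism from $2\gamma(\sigma,x)$ to $2\gamma(\sigma',x)$ that begins with a brace and ends with an inverted brace. Their curves $s,s'$ satisfy $d_\sigma(s,\sigma')\le2B$ and $d_{\sigma'}(s',\sigma)\le2B$.
2. Suppose $\sigma'\in\mathcal D$, $d(\sigma,\mathcal D)\ge10$, and $\sigma$ splits a class $x$ that vanishes in $H_1(H)$. Then $2\gamma(\sigma,x)$ bounds an oriented incompressible surface in $H$ that is a brace in a collar of $\partial H$. Its curve $s$ satisfies $d_\sigma(s,\sigma')\le2B$.

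In either case, let $E$ be the exterior of the surface with the half-blocks removed. Mark the gaps at the ends and the annuli adjoining the half-blocks. Then every component of $E$ is sound.

*Proof.* (1) Write $\gamma,\gamma'$ for the undoubled cycles. Apply Lemma 5.4 with $c=\sigma'$ to obtain $s$ and $\gamma_1$. Next apply it upside down to $\gamma'$ and $\gamma_1$, taking for $c$ a component $\delta$ of $\gamma$. This gives $s'$ and $\gamma_1'$ with
$$\kappa(\gamma_1,\gamma_1')\le\kappa(\gamma,\gamma')-2.$$
The projection bounds follow from Lemma 5.4 and (P1), because $\delta$ is disjoint from $\sigma$.

Join the two braces by a minimal cobordism from $2\gamma_1$ to $2\gamma_1'$. The result has $-\chi\le2\kappa(\gamma,\gamma')$. A closed component would contain one of the horizontal pants, and discarding it would contradict (3). So the result is a cobordism, and it is minimal by (3).

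(2) Repeat the argument for surfaces in $H$, using a single brace. In Lemma 5.4, replace the annulus $c\times I$ by a disc bounded by $\sigma'$. Every boundary curve that occurs is within distance 2 of $\sigma$, so it is nontrivial in $H$. Hence no disc components arise, and the proofs of incompressibility and of (3) are unchanged.

It remains to check soundness. The cores of the marked annuli are nontrivial in $\Sigma\times I$ or $H$. Each marked annulus joins the positive side of the surface to its negative side. So no closed curve in $\partial E$ meets the annuli in exactly one spanning arc.

If the boundary of a disc in $E$ misses the annuli, it bounds a disc in the surface, by incompressibility. That second disc contains no boundary curve of a marked annulus, since these curves are nontrivial. So it lies in $\partial E$. ∎

### 5.4 The criterion

The involutions $\iota_\sigma$ preserve classes modulo 2, so we need one further operation. A *junction from $x$ to $y$* is a triple $(\sigma^-,\tau,\sigma^+)$ of separating curves, with $\sigma^\pm\ne\tau$, for which there are oriented non-separating curves $\delta,\delta',\eta,\eta'$ such that:

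- $\delta,\eta$ lie on one side of $\tau$, and $\delta',\eta'$ lie on the other;
- $i(\delta,\eta)\ge2$ and $i(\delta',\eta')\ge2$;
- $x=[\delta]+[\delta']$ and $y=[\eta]+[\eta']$;
- $\sigma^-$ misses $\delta\cup\delta'$, and $\sigma^+$ misses $\eta\cup\eta'$.

Then $\gamma(\sigma^-,x)=\delta+\delta'$ and $\gamma(\sigma^+,y)=\eta+\eta'$.

**Proposition 5.6.** Let $M=H\cup(\Sigma\times I)\cup H'$, where the handlebodies have disc sets $\mathcal D,\mathcal D'$. Let $\sigma_0,\dots,\sigma_{m+1}$ be a $6B$-chain with $\sigma_0\in\mathcal D$ and $\sigma_{m+1}\in\mathcal D'$. Let $2\le p\le m-1$, and let $x_0,\dots,x_m$ be homology classes, each taken up to sign. Suppose that:

1. $x_0$ vanishes in $H_1(H)$, and $x_m$ vanishes in $H_1(H')$;
2. for $1\le j\le m$ with $j\ne p$, the curve $\sigma_j$ splits $x_{j-1}$, and $x_j$ is $x_{j-1}$ or $\iota_{\sigma_j}x_{j-1}$;
3. $(\sigma_{p-1},\sigma_p,\sigma_{p+1})$ is a junction from $x_{p-1}$ to $x_p$;
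4. $d(\sigma_1,\mathcal D)\ge10$ and $d(\sigma_m,\mathcal D')\ge10$, and $d(\sigma_j,\sigma_{j+1})\ge10$ for $1\le j<m$ with $j\ne p-1,p$.

Then $M$ contains a two-sided incompressible surface of positive genus.

*Proof.* For each $j\ne p-1,p$, take the surface given by Lemma 5.5 for $x_j$, $\sigma_j$ and $\sigma_{j+1}$. Place these in order in $H$, in consecutive slabs of $\Sigma\times I$, and in $H'$. Leave one slab for the junction.

In that slab, let $Y,Y'$ be the components of the complement of an annulus around $\tau=\sigma_p$. Writing $N(\cdot)$ for an annular neighbourhood, put
$$V=\big(N(\delta)\times[0,\tfrac13]\big)\cup\big(Y\times[\tfrac13,\tfrac23]\big)\cup\big(N(\eta)\times[\tfrac23,1]\big).$$
Define $V'$ similarly, using $\delta',Y',\eta'$. Place the frontier of $V\cup V'$ in the slab.

The unoriented boundaries of consecutive surfaces agree, so their union is a closed surface $\hat F$. Cut its exterior along all the marked annuli of Lemma 5.5. Also cut along the annulus around $\tau$ at the middle of the junction slab. There are four kinds of piece.

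- **Components of the exteriors $E$.** These are sound by Lemma 5.5.
- **$V$ and $V'$.** These are sound by the torus case of Lemma 5.3.
- **The union of the two half-blocks at $\sigma_j$, for $|j-p|\ge2$.** This is a product $Z\times I$. Its marked annuli include those around the two brace curves $s^-\times0$ and $s^+\times1$. We have $d_{\sigma_j}(s^-,s^+)\ge6B-4B>B$. By (P1) and Lemma 5.3, the piece is sound.
- **A half-block next to the junction, together with the adjoining part of the junction slab.** This is again a product $Z\times I$. It is marked by a brace curve $s$ at one end and by $\tau$ at the other. Since $d_{\sigma_{p\pm1}}(s,\tau)\ge6B-2B>B$, it is sound for the same reason.

Lemma 5.2 completes the proof. ∎

## 6. Proof of Theorem B

Separating twists act trivially on homology, and the other letters will be rare. We undo the effect of those letters using the involutions $\iota_\sigma$, working inward from both handlebodies. A junction then joins the two halves.

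### 6.1 Choice of $a$ and $b$

Let $\Gamma<\mathrm{Sp}(4,\mathbb Z)$ be generated by all the elements $\pm\iota_\sigma$. Since $\mathrm{Mod}(\Sigma)$ surjects onto $\mathrm{Sp}(4,\mathbb Z)$, the subgroup $\Gamma$ is normal. Mennicke [Me] proved that every non-central normal subgroup of $\mathrm{Sp}(4,\mathbb Z)$ contains a principal congruence subgroup $\Gamma(q)$.

So $\Gamma$ has finite index, and $\Gamma/\{\pm1\}$ is generated by a finite set $\mathcal I$ of the involutions $\iota_\sigma$. Let $|h|$ denote word length in $\mathcal I$. Fix a set $\mathcal R\ni1$ of coset representatives for $\Gamma$. Fix also a primitive class $e$ that vanishes in $H_1(H)$.

**Lemma 6.1.** For any primitive classes $u,v$, there is a junction from some $x\in\Gamma u$ to some $y\in\Gamma v$.

*Proof.* Let $p$ be a prime dividing $q$. For a uniformly random symplectic splitting of $\mathbb F_p^4$, a given nonzero vector lies in one of the summands with probability $2/(p^2+1)<1/2$. So there is a splitting for which neither $u$ nor $v$ lies in a summand.

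The group $\mathrm{Sp}(4,\mathbb Z)$ surjects onto $\prod_{p\mid q}\mathrm{Sp}(4,\mathbb F_p)$. Hence there is a separating curve $\tau$ for which all four components of $u$ and $v$ are nonzero modulo every $p\mid q$.

Each component is then congruent modulo $q$ to a primitive vector of $\mathbb Z^2$. The set of such primitive vectors is invariant under the level $q$ subgroup of $\mathrm{SL}(2,\mathbb Z)$, so it is not contained in finitely many lines. We may therefore choose these vectors to be the classes of curves $\delta,\delta',\eta,\eta'$ with $i(\delta,\eta)\ge2$ and $i(\delta',\eta')\ge2$.

The group $\Gamma(q)$ is transitive on the primitive vectors in a given class modulo $q$. So $[\delta]+[\delta']\in\Gamma u$ and $[\eta]+[\eta']\in\Gamma v$. Finally, infinitely many separating curves miss a given pair, so we can choose $\sigma^\pm$. ∎

We now make a finite ordered list of *items*. Each item is a separating curve or a junction. The list contains:

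- **(a)** for each $r\in\mathcal R$ and $\iota\in\mathcal I$, a curve $c$ with $\iota_c=\pm r\iota r^{-1}$;
- **(b)** for each $r,r'\in\mathcal R$, a sequence of curves whose involutions successively carry $re$ to $\pm x$, then a junction from $x$ to $y$, then a sequence of curves whose involutions carry $y$ to $\pm r'e$.

The sequences in (b) exist by Lemma 6.1. Add one arbitrary separating curve at the start of the list and two at the end.

We may move each item by an element of the Torelli group without changing its homological data. We use this freedom to make the whole list a $20B$-chain in which the last curve of each item is at distance at least 20 from the first curve of the next.

First, in each junction, replace $\sigma^+$ by $T_\tau^k\sigma^+$ for large $k$. Then treat the items in order. Let $c$ be the last curve already placed, and do the following to the next item.

1. Move it far from $c$ by a power of a pseudo-Anosov element of the Torelli group.
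2. Apply a high power of $T_c$ to it.
3. Apply to it a high power of the twist about its own first curve.

By (P2), this gives the required annular distances. Write the resulting chain as
$$a,\ c_1,\ \dots,\ c_L,\ b.$$
This defines $a$ and $b$, independently of $S$.

### 6.2 A long chain along the walk

Fix a separating curve $\sigma_0\in\mathcal D$, and put $\sigma_\infty=w_n\sigma_0$. Divide the word into consecutive pairs of letters. Call a pair a *gadget* if it has the form $s_ts_{t+1}=T_a^kT_b^l$. Its *frame* is $f=w_t$, and its *string* is $fc_1,\dots,fc_L$.

**Lemma 6.2.** For large $N$, with high probability there is a set of at least $n/24$ gadgets, called *good*, with the following properties. Their strings are at distance at least 10 from $\mathcal D$ and from $w_n\mathcal D$. The sequence consisting of $\sigma_0$, their strings in order, and $\sigma_\infty$ is a $17B$-chain.

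*Proof.* For large $N$, each pair is a gadget with probability at least $1/5$. So with high probability the number $m$ of gadgets is at least $n/12$.

*Step 1: compatibility.* Condition on the shapes of the letters. Call two gadgets, with frames $f$ before $f'$, *compatible* if
$$d_{fb}(fc_L,f'c_1)\quad\text{and}\quad d_{f'a}(fc_L,f'c_1)$$
are both defined and exceed $B$.

Write $f'=fT_b^l\,u\,T_a^k$, where $u$ is the product of the intervening letters. The first quantity equals $d_b(T_b^{-l}c_L,\,uT_a^kc_1)$. Given $u$, it is undefined for at most one $k$. For every other $k$, by (P2), it is at most $B$ for at most $3B+1$ values of $l$. The second quantity is symmetric. So, conditional on all exponents other than these two, incompatibility has probability at most $4B/N$.

*Step 2: pruning.* Repeatedly delete the leftmost two gadgets that are adjacent in the current list and incompatible. (This is in the spirit of Gouëzel's pivotal times [Go].) The deleted pairs form a non-crossing partial matching of the $m$ gadgets. There are at most $3^m$ such matchings.

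Fix a matching with $j$ pairs, and examine its pairs in order of increasing length. The two exponents $k,l$ used for a pair in Step 1 play no part in the events for the earlier pairs. So all $j$ pairs are incompatible with probability at most $(4B/N)^j$.

Hence the probability that more than $m/4$ gadgets are deleted is at most $3^m(4B/N)^{m/8}$. For large $N$ this tends to 0.

For consecutive surviving gadgets, (P1) and (P3) give
$$d_{fc_L}(fb,f'c_1)\le B,\qquad d_{f'c_1}(f'a,fc_L)\le B.$$
So the strings of the survivors concatenate to a $19B$-chain.

*Step 3: the ends.* The curves $w_ta,w_tc_1,\dots,w_tb$ are within a fixed distance of $w_t\mathcal D$. Apply Maher's theorem to $w_t$ and to $w_t^{-1}w_n$. It shows that the expected number of $t$ for which one of these curves is within distance 10 of $\mathcal D$ or $w_n\mathcal D$ is $o(n)$. Discard the gadgets at those times. By Markov's inequality, with high probability this discards at most $m/8$ gadgets.

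Also discard a gadget if
$$d_{fa}(\sigma_0,fc_1)\le B\quad\text{or}\quad d_{fb}(fc_L,\sigma_\infty)\le B.$$
Given the shapes and all earlier letters, the first event has probability at most $4B/N$, by (P2). The same bound holds for the second event, given the shapes and all later letters. Each of the two counts is therefore dominated by a binomial variable. For large $N$, with high probability they total at most $m/8$.

At least $m/2\ge n/24$ gadgets remain, and we call these good. By Lemma 5.1 their strings form a $17B$-chain. By (P1) and (P3), as in Step 2, adjoining $\sigma_0$ and $\sigma_\infty$ preserves this property. ∎

### 6.3 Choosing the classes

Call a letter a *defect* if it is not one of the added powers of $T_a$ or $T_b$. With high probability there are at most $|S|n/N$ defects. Only defects can act nontrivially on homology.

For $s\in S$ and $r\in\mathcal R$, write $s_*^{\pm1}r=r'h_0$ with $r'\in\mathcal R$ and $h_0\in\Gamma$. Let $A$ be the largest length $|h_0|$ that occurs. It is independent of $N$.

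Scan the word from left to right, carrying a homology class $x$ that starts at $e$. At time $t$, maintain an expression
$$(w_t)_*^{-1}x=\pm\,rhe,\qquad r\in\mathcal R,\ h\in\Gamma.$$
Initially $r=h=1$. Passing a defect leaves $x$ unchanged, updates $r$, and increases $|h|$ by at most $A$.

On reaching a good gadget with frame $f$, do nothing if $|h|=0$. Otherwise let $\iota$ be the first letter of a shortest word for $h$. Take the curve $c$ from (a) with $\iota_c=\pm r\iota r^{-1}$, and replace $x$ by $\iota_{fc}x$. This replaces $h$ by $\iota h$, and so lowers $|h|$ by 1. If $fc$ splits $x$, *select* the curve $fc$. If it does not, the replacement changes $x$ at most by a sign, and we select nothing.

The total increase in $|h|$ is at most $A|S|n/N$. So the scan arrives with $|h|>0$ at no more than $A|S|n/N$ good gadgets.

Perform the same scan from right to left, starting with the class $(w_n)_*e$, which vanishes in the second handlebody. The same bound holds.

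If $N>48A|S|$, there is therefore a good gadget that both scans reach with $|h|=0$. Let $f$ be its frame, and stop both scans on arrival there. They carry the classes $\pm f_*re$ and $\pm f_*r'e$ for some $r,r'\in\mathcal R$.

Connect these two classes using the $f$-image of the sequence (b) for $r,r'$. Select its junction and its curves, again omitting any curve that does not split the current class.

List $\sigma_0$, the selected curves in order, and $\sigma_\infty$. By Lemmas 6.2 and 5.1, this list is a $15B$-chain. The classes carried between its curves satisfy conditions 1–3 of Proposition 5.6. At the two outer curves of the junction, the class is left unchanged.

It remains to check condition 4. The distances to the disc sets are given by Lemma 6.2. Let $\sigma$ be the last curve of a selected item, and let $\sigma'$ be the next selected curve. The curve $c_L$ is never selected, so $\sigma$ has a successor $c$ in its own string, and $d(\sigma,c)\ge20$. Either $\sigma'=c$, or $d_c(\sigma,\sigma')>B$ by Lemma 5.1. In the second case (P4) gives $d(\sigma,\sigma')\ge19$.

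By Proposition 5.6, with high probability $M(w_n)$ contains a two-sided incompressible surface of positive genus. By Maher's theorem it is also hyperbolic, and hence irreducible, with high probability. So it is Haken with high probability. ∎
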